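\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\title{Eigenvalue variance bounds and bulk universality\\ without independence or invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
{\it We study real symmetric and Hermitian random matrices under two assumptions only: the logarithm of the density has a bounded Hessian, and the law satisfies Gaussian concentration. The number of eigenvalues below any level is shown to have variance $O(\log N)$ and Gaussian tails at all scales, for every size $N$. Eigenvalues in the bulk have variance $O(\log N/N^2)$, and their local statistics at any fixed energy are given by the sine process. The main tool is a dimension-free Wegner estimate in Hilbert--Schmidt norm, which is combined with stochastic localization. Rates of convergence for the empirical spectral measure follow. The results apply to all multi-matrix models with a uniformly convex polynomial potential, with no smallness condition on the interaction.}

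\bigskip\bigskip

The fine behavior of the spectrum of a large random matrix is well understood for two families. For Wigner matrices, independence of the entries leads to a closed approximate equation for the resolvent. For invariant ensembles, the joint law of the eigenvalues is explicit. In both cases the eigenvalues are very rigid, and their local statistics agree with those of the Gaussian Orthogonal or Unitary Ensemble (GOE, GUE). The same behavior is expected of a much wider class of matrices. In this paper we show that it follows from two analytic properties of the law of the matrix, with no algebraic structure at all.

Denote by $\lambda_1\leq\dots\leq\lambda_N$ the eigenvalues and by $\Nc_E$ the number of those in $(-\infty,E]$. For the GUE, Gustavsson \cite{Gu} proved that in the bulk $\Nc_E$ has variance of order $\log N$, and that $\lambda_j$ fluctuates on the scale $\sqrt{\log N}/N$. Dallaporta \cite{Da} obtained the finite range bound $\Var(\lambda_j)\leq C\log N/N^2$ for Wigner matrices matching four Gaussian moments, using the rigidity theorem of Erd\H{o}s, Yau and Yin \cite{EYY}. For general Wigner matrices, Bourgade, Lopatto and Zeitouni \cite{BLZ} established sharp Gaussian tails in the bulk, for deviations up to the order $\log N/N$. Optimal bounds for $\beta$-ensembles are due to Bourgade, Mody and Pain \cite{BMP}. Rigidity up to logarithmic factors for a deterministic matrix plus Gaussian noise is due to Huang and Landon \cite{HL}.

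Less is known outside these families. For correlated entries, rigidity up to a factor $N^\varepsilon$ and bulk universality hold under decay assumptions on the correlations \cite{AEK,EKS}. The proofs go through the matrix Dyson equation, which must describe the limiting spectrum. For general models of several interacting matrices, Figalli and Guionnet \cite{FG} proved universality when the interaction is small.

Concentration of measure is a method which needs no structure. It was applied to spectral measures by Guionnet and Zeitouni \cite{GZ}, and it gives the rate $N^{-2/3}$, up to logarithms, for the distance from the empirical spectral measure to its mean \cite{BG,MM}. This corresponds to fluctuations of order $N^{1/3}$ for $\Nc_E$. Concentration alone cannot produce rigidity: a diagonal matrix with independent centered Gaussian entries of variance $1/N$ is as concentrated as a GUE matrix, yet $\Var(\Nc_0)=N/4$. Our results say that it is enough to add an upper bound on the Hessian of the potential.

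Let $\Hc_N$ be the space of $N\times N$ real symmetric ($b=1$) or complex Hermitian ($b=2$) matrices, with scalar product $\Tr(AB)$ and Hilbert--Schmidt norm $\|\cdot\|_2$. Gradients and Lipschitz constants refer to this structure, and $\|\cdot\|$ is the operator norm. Set $n=bN/2$. We consider a random matrix $H\in\Hc_N$ with density proportional to $e^{-nV}$, where $V:\Hc_N\to\R$ may depend on $N$. The GOE and GUE correspond to $V(A)=\frac12\|A\|_2^2$. For constants $0<\alpha\leq\beta$, the assumptions are the following.
\begin{itemize}
\item[(C1)] $V$ is differentiable and $\nabla V$ is $\beta$-Lipschitz.
\item[(C2)] For all $1$-Lipschitz $\varphi:\Hc_N\to\R$ and $s\in\R$, \ $\E\, e^{s(\varphi(H)-\E\varphi(H))}\leq e^{s^2/(2\alpha n)}$.
\end{itemize}
Both hold as soon as $\alpha\leq\nabla^2V\leq\beta$ (see \cite{Le}). This covers Gaussian matrices with any mean and any pattern of correlations, provided the covariance operator has its spectrum in $[\frac1{\beta n},\frac1{\alpha n}]$. Convexity is not required. For instance, deformed Wigner matrices are included if the law of the entries satisfies a logarithmic Sobolev inequality and has a log-density with bounded second derivatives. We write $\kappa=\beta/\alpha$.

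\begin{thm}[counting function]\label{thm:count}
There are universal constants $c,C>0$ such that, under {\rm (C1)} and {\rm (C2)}, for all $N\geq1$, $E\in\R$ and $0<u\leq N$,
\begin{equation}\label{eq:main}
\P\big(|\Nc_E-\E\Nc_E|\geq u\big)\leq2\exp\Big(-\frac{c\,u^2}{\kappa+\log(N/u)}\Big).
\end{equation}
In particular, $\Var(\Nc_E)\leq C(\kappa+\log N)$.
\end{thm}

The GUE shows that this is of the correct order both for the variance and for $u$ proportional to $N$. The term $\kappa$ is also needed, as one sees by adding to a GUE matrix a Gaussian multiple of the identity with standard deviation $\sqrt\kappa/N$.

Let $L_N=\frac1N\sum_j\delta_{\lambda_j}$ and $\mu_N=\E L_N$. Define $\gamma_j$ by $\mu_N((-\infty,\gamma_j])=(j-\frac12)/N$, with $\gamma_j=-\infty$ for $j<1$ and $\gamma_j=+\infty$ for $j>N$. By \eqref{eq:main}, for all integers $1\leq j,k\leq N$,
\[\P\big(\lambda_j\notin[\gamma_{j-k},\gamma_{j+k}]\big)\leq4\exp\Big(-\frac{c\,k^2}{\kappa+\log(N/k)}\Big).\]
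Nothing is assumed here on the shape of the spectrum. Edges, cusps and outliers are all allowed.

For the next statements, fix $\alpha,\beta,K$ and denote by $\mathcal C$ the class of random matrices, of any size, satisfying (C1), (C2) and $\|\E H\|\leq K$. No formula for the limiting spectrum is available in this generality, so the bulk has to be defined from $\mu_N$ itself. Set
\[m_N(z)=\int\frac{d\mu_N(x)}{x-z},\qquad\varrho_N(E)=\frac1\pi\Im m_N\big(E+\ii N^{-1/2}\big).\]
By the sine process we mean the bulk limit, with unit intensity, of the GOE if $b=1$ and of the GUE if $b=2$.

\begin{thm}[local statistics]\label{thm:univ}
\begin{enumerate}
\item[(i)] For $H\in\mathcal C$, $|\varrho_N(x)-\varrho_N(y)|\leq C|x-y|^{1/63}$, where $C$ depends only on $\alpha,\beta,K$.
\item[(ii)] Consider any sequence of matrices in $\mathcal C$ with $N\to\infty$, and energies $E_N$ such that $\inf\varrho_N(E_N)>0$. Then the point process $\sum_j\delta_{N\varrho_N(E_N)(\lambda_j-E_N)}$ converges in distribution to the sine process.
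\end{enumerate}
\end{thm}

If $\mu_N$ converges weakly, the limit therefore has a H\"older continuous density, and universality holds at every point where this density is positive.

\begin{thm}[in the bulk]\label{thm:bulk}
For every $\rho_0>0$ there is $C=C(\alpha,\beta,K,\rho_0)$ such that, for $H\in\mathcal C$ of size $N\geq2$ and every $j$ with $\varrho_N(\gamma_j)\geq\rho_0$,
\[\Var(\lambda_j)\leq\E\big[(\lambda_j-\gamma_j)^2\big]\leq C\,\frac{\log N}{N^2}.\]
\end{thm}

For large $N$, the condition on $j$ excludes at most a proportion $O(\rho_0)$ of the indices. Theorem~\ref{thm:count} also replaces the rate $N^{-2/3}$ above by the rate known for the GUE. Below, $d_K$ is the Kolmogorov distance and $W_1$ is the $1$-Wasserstein distance.

\begin{cor}\label{cor:rate}
There is $C=C(\alpha,\beta,K)$ such that, for $H\in\mathcal C$ of size $N\geq2$,
\[\E\big[d_K(L_N,\mu_N)\big]\leq C\,\frac{\log N}{N},\qquad\E\big[W_1(L_N,\mu_N)\big]\leq C\,\frac{\sqrt{\log N}}{N}.\]
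\end{cor}

The main application concerns $d$ matrices with joint density proportional to $\exp(-n\Tr P(H_1,\dots,H_d))$, where $P$ is a non-commutative polynomial and $\Tr P$ is uniformly convex. Such models are known to converge at the global scale \cite{GS}. We prove the variance bounds and bulk universality for each $H_i$, whatever the strength of the interaction (Theorem~\ref{thm:multi}). To our knowledge, neither was known for general convex $P$ outside the perturbative regime of \cite{FG}.

The proof of Theorem~\ref{thm:count} has two steps. The first is a bound, independent of $N$, on the Hilbert--Schmidt norm of the \emph{mean} gradient of $\Nc_E$. The trace of this mean gradient is, up to sign, the density of states. It was bounded by conditioning on a minor in \cite{ESY} for Wigner matrices, and in \cite{APSSS} for Gaussian perturbations of a fixed matrix. We also condition on a minor, but the norm is stronger and the entries are dependent. The second step reveals $H$ through a Gaussian noise of decreasing size. This is Eldan's stochastic localization \cite{El}, used in the spirit of the semigroup approach to superconcentration \cite{Ch}. Each dyadic scale of the noise contributes a bounded amount to the variance, which accounts for the logarithm.

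The same process shows that $H$ is very close to a matrix with a small Gaussian component, an idea which goes back to the reverse heat flow of \cite{EPRSY}. Theorem~\ref{thm:univ} then follows from Theorem~\ref{thm:count} and the work of Landon, Sosoe and Yau \cite{LSY} on Dyson Brownian motion. Condition (C1) is used throughout. Our results thus do not contain those quoted above for discrete entries, and we leave open the case of general isotropic log-concave matrices.

Section~\ref{sec:count} proves Theorem~\ref{thm:count}. Section~\ref{sec:bulk} is concerned with the bulk of the spectrum and proves Theorems~\ref{thm:univ} and~\ref{thm:bulk}. Corollary~\ref{cor:rate} is derived in Section~\ref{sec:rate}, and Section~\ref{sec:multi} treats multi-matrix models.

The letters $C$ and $c$ stand for positive constants whose value may change. They are universal in Section~\ref{sec:count}, and may depend on $\alpha,\beta,K$ in Sections~\ref{sec:bulk} and~\ref{sec:rate}. We write $\langle A\rangle=\frac1N\Tr A$. The following standard fact will be used several times. If $A\in\Hc_N$ is random and $\E\, e^{s\,v^*Av}\leq e^{s^2\sigma^2/(2n)}$ for all real $s$ and unit vectors $v$, then a union bound over a $\frac14$-net of the sphere gives
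\begin{equation}\label{eq:net}
\P\big(\|A\|\geq x\sigma\big)\leq2\cdot9^{2N}e^{-nx^2/8}\leq e^{-Nx^2/32},\qquad x\geq13.
\end{equation}
Under (C2), this applies to $H-\E H$ with $\sigma^2=1/\alpha$.

\section{Deviation inequalities for the counting function}\label{sec:count}

\subsection{A Wegner estimate in Hilbert--Schmidt norm}

This subsection establishes the estimate on which the whole paper rests.

\begin{prop}\label{prop:wegner}
Let $X\in\Hc_N$ have density $e^{-U}$, where $\theta_0\leq\nabla^2U\leq\theta$ in the sense of distributions for some $\theta_0>0$. Then, for every $E\in\R$,
\[\big\|\E\big[\Nc_E(X)\nabla U(X)\big]\big\|_2\leq C\sqrt\theta.\]
\end{prop}

The lower bound $\theta_0$ only serves to justify integrations by parts. Formally, the matrix in the statement is $-\E[\delta(X-E)]$.

\begin{proof}
After mollifying $U$, we may assume that it is smooth. Replacing $X$ by $\sqrt\theta(X-E)$ reduces the problem to $\theta=1$ and $E=0$. Call $D$ the matrix to be bounded. The assumptions are preserved under conjugation by a fixed orthogonal or unitary matrix, so we may also assume that $D$ is diagonal.

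For $\eta>0$, set $\psi_\eta(\lambda)=\eta^2/(\lambda^2+\eta^2)$. Let $X^{(k)}$ be $X$ with row and column $k$ removed. It is almost surely invertible. Let $\eta_k$ be the largest $\eta\in(0,1]$ such that $\Tr\psi_\eta(X^{(k)})\leq3$. By interlacing, an interval contains at most one more eigenvalue of $X$ than of $X^{(k)}$, whence
\begin{equation}\label{eq:four}
\Tr\psi_{\eta_k}(X)\leq4.
\end{equation}
Since $\psi_\eta$ increases with $\eta$, the numbers $p_k=\psi_{\eta_k}(X)_{kk}$ satisfy
\[\sum_{k=1}^Np_k\leq\Tr\psi_{\max_k\eta_k}(X)\leq4.\]
It is therefore enough to prove that
\begin{equation}\label{eq:goal}
D_{kk}^2\leq C\,\E[p_k].
\end{equation}

Fix $k$, condition on $X^{(k)}$, and denote by $\E'$ the conditional expectation. Then $\eta=\eta_k$ is a constant. The remaining variables are $h=X_{kk}$ and the rest $x$ of column $k$. We regard $(h,x)$ as a point of a real Euclidean space, on which $\nabla^2U\leq2$. For a vector field $Z$ on this space, put $\delta(Z)=Z\cdot\nabla U-\dv Z$. If $Z$ is smooth and bounded with bounded derivatives, two integrations by parts give
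\begin{equation}\label{eq:bochner}
\E'\big[\delta(Z)^2\big]=\E'\big[Z\cdot(\nabla^2U)Z+\Tr\big((\nabla Z)^2\big)\big]\leq\E'\big[2|Z|^2+\|\nabla Z\|_2^2\big].
\end{equation}

\smallskip\noindent\emph{Step 1: a change of direction.}
Let $S=h-x^*(X^{(k)})^{-1}x$. The matrix $X$ is congruent to $X^{(k)}\oplus S$, so $\Nc_0(X)=\Nc_0(X^{(k)})+\mathbf 1_{S\leq0}$. As $\E'[\partial_hU]=0$,
\[D_{kk}=\E\,\E'\big[\mathbf 1_{S\leq0}\,\partial_hU\big].\]
Let $v$ be the vector with $k$-th coordinate $1$ and other coordinates $-(X^{(k)})^{-1}x$, so that $Xv=Se_k$. Let $\xi=\psi_\eta(X)e_k$, and let $\Xi$ be the vector field which moves $X$ in the direction $\frac12(\xi e_k^*+e_k\xi^*)$. Differentiating $S$ gives $\Xi\cdot\nabla S=\Re(v^*\xi)$. On the hypersurface $\{S=0\}$ we have $Xv=0$, hence $\psi_\eta(X)v=v$ and
\[\Xi\cdot\nabla S=1=\partial_hS.\]
The fields $\Xi$ and $\partial_h$ thus have the same normal component on $\{S=0\}$. By the divergence theorem, $\E'[\mathbf 1_{S\leq0}\,\partial_hU]=\E'[\mathbf 1_{S\leq0}\,\delta(\Xi)]$. Consequently,
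\begin{equation}\label{eq:Dkk}
|D_{kk}|\leq\E\,\E'|\delta(\Xi)|.
\end{equation}

\smallskip\noindent\emph{Step 2: the size of $\Xi$.}
First, $|\Xi|^2\leq|\xi|^2\leq p_k$. Next, let $G=(X-\ii\eta)^{-1}$, so that $\psi_\eta(X)=\frac\eta{2\ii}(G-G^*)$. Under a variation $dX=we_k^*+e_kw^*$,
\[d(Ge_k)=-G_{kk}\,Gw-(w^*Ge_k)\,Ge_k,\]
and likewise for $G^*$. We have $\eta\|G\|_2\leq2$ by \eqref{eq:four}, and $\eta|Ge_k|^2=\Im G_{kk}$. Hence
\[\|\nabla\Xi\|_2\leq C\eta\big(|G_{kk}|\,\|G\|_2+|Ge_k|^2\big)\leq C|G_{kk}|.\]
Set $\Psi=\psi_\eta(X^{(k)})$ and $q=\eta^2+x^*\Psi x$. The Schur complement formula gives $\Im(-1/G_{kk})=q/\eta$, so that $p_k=\eta\Im G_{kk}=q|G_{kk}|^2$. In summary,
\begin{equation}\label{eq:size}
|\Xi|^2\leq p_k,\qquad q\,\|\nabla\Xi\|_2^2\leq Cp_k.
\end{equation}

\smallskip\noindent\emph{Step 3: a negative moment of $q$.}
We claim that $\E'[1/q]\leq12$. This is clear if $\eta=1$. Otherwise $\Tr\Psi=3$. Since $0\leq\Psi\leq1$, we have $|\Psi x|^2\leq|\Psi^{1/2}x|^2\leq q$. Therefore
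\[\dv_x\frac{\Psi x}{q}=\frac{3b}q-\frac{2|\Psi x|^2}{q^2}\geq\frac1q.\]
Integration by parts and the Cauchy--Schwarz inequality yield
\[\E'[1/q]\leq\E'\Big[\frac{\Psi x\cdot\nabla_xU}q\Big]\leq\E'[1/q]^{1/2}\;\E'\big[|\Psi^{1/2}\nabla_xU|^2\big]^{1/2}.\]
The last expectation equals $\E'[\Tr(\Psi\nabla_x^2U)]\leq6b$, with the trace taken over the reals. The claim follows.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $\chi=(q/(1+q))^{1/2}$. From $|\nabla q|\leq2\sqrt q$ we get $|\nabla\chi|\leq1$. Since $\chi^2\leq\min(1,q)$, \eqref{eq:bochner} and \eqref{eq:size} show that $\E'[\delta(\chi\Xi)^2]\leq C\,\E'[p_k]$. Now
\[\delta(\Xi)=\chi^{-1}\big(\delta(\chi\Xi)+\nabla\chi\cdot\Xi\big),\]
and $\E'[\chi^{-2}]\leq13$ by Step 3. The Cauchy--Schwarz inequality gives $\E'|\delta(\Xi)|\leq C\,\E'[p_k]^{1/2}$. Together with \eqref{eq:Dkk} and Jensen's inequality, this proves \eqref{eq:goal}.
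\end{proof}

\subsection{Observing the matrix through Gaussian noise}\label{sec:noise}

Let $(B_t)$ be a Brownian motion in $\Hc_N$, independent of $H$, such that $\Tr(AB_t)$ has variance $t\|A\|_2^2/n$. Thus $B_1$ is a GOE or GUE matrix. Set $Y_t=H+B_t$, write its density as a multiple of $e^{-nV_t}$, and let $\tau=1/(8\beta)$. Given $Y_t=y$, the matrix $H$ has density proportional to $e^{-U}$ with
\begin{equation}\label{eq:post}
U(A)=nV(A)+\frac n{2t}\|A-y\|_2^2,\qquad n\Big(\frac1t-\beta\Big)\leq\nabla^2U\leq n\Big(\frac1t+\beta\Big).
\end{equation}
Differentiation under the integral sign gives
\begin{equation}\label{eq:tweedie}
\E[H\,|\,Y_t=y]=y-t\nabla V_t(y),\qquad\nabla^2V_t(y)=\frac1t-\frac n{t^2}\Cov(H\,|\,Y_t=y).
\end{equation}
For $t\leq\tau$, the Cram\'er--Rao and Brascamp--Lieb \cite{BL} inequalities place this covariance between $\frac t{n(1+\beta t)}$ and $\frac t{n(1-\beta t)}$. Hence
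\begin{equation}\label{eq:hess}
-2\beta\leq\nabla^2V_t\leq2\beta,\qquad0<t\leq\tau.
\end{equation}

Fix $t\leq\tau$. By time reversal (see \cite{HP}), the process $Z_r=Y_{t-r}$, $0\leq r\leq t$, solves
\begin{equation}\label{eq:sde}
dZ_r=-\nabla V_{t-r}(Z_r)\,dr+d\widetilde B_r,
\end{equation}
where $\widetilde B$ is a copy of $B$ independent of $Y_t$. For a Lipschitz function $F$ on $\Hc_N$, set $F_s(y)=\E[F(H)\,|\,Y_s=y]$. Then $F_{t-r}(Z_r)$ is a martingale, and It\^o's formula gives
\begin{equation}\label{eq:mart}
F(H)=F_t(Y_t)+\int_0^t\nabla F_{t-r}(Z_r)\cdot d\widetilde B_r.
\end{equation}

We apply this to a smoothed counting function. Let $\phi$ be a smooth, compactly supported probability density on $\R$ with $\phi\leq2/\varepsilon$, and let
\[F(A)=\int\Nc_E(A)\,\phi(E)\,dE,\qquad\text{so that}\quad\nabla F(A)=-\phi(A).\]

\begin{prop}\label{prop:lip}
Under {\rm (C1)}, for $0<t\leq\tau$,
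\[L(t):=\sup_y\|\nabla F_t(y)\|_2\leq C\sqrt N\min\big(\varepsilon^{-1},t^{-1/2}\big).\]
Moreover, $\mu_N$ has a density bounded by $\Lambda=C_0\sqrt\beta$, with $C_0$ universal.
\end{prop}

\begin{proof}
Under the conditional law \eqref{eq:post}, integration by parts gives $\E[\nabla F]=\E[F\nabla U]$. Proposition~\ref{prop:wegner}, averaged over $E$, then shows that for every $y$,
\begin{equation}\label{eq:meangrad}
\big\|\E[\nabla F(H)\,|\,Y_t=y]\big\|_2\leq C\sqrt{N/t}.
\end{equation}
Take $t=\tau$, use $|\Tr A|\leq\sqrt N\|A\|_2$, and average over $y$. This gives $\int\phi\,d\mu_N\leq C_0\sqrt\beta$ for every $\phi$, which is the second assertion.

Let $J_r$ be the Jacobian matrix of the flow of \eqref{eq:sde} from time $r$ to time $t$. It satisfies $\partial_rJ_r=J_r\nabla^2V_{t-r}(Z_r)$ and $J_t=\mathrm{Id}$, and
\[\nabla F_{t-r}(Z_r)=\E\big[J_r^{\mathsf T}\nabla F(H)\,|\,Z_r\big].\]
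By \eqref{eq:hess}, $L(t)\leq e^{2\beta t}\sup\|\nabla F\|_2\leq C\sqrt N/\varepsilon$. Integrating the equation for $J_r$ also gives
\[\nabla F_t(y)=\E[\nabla F(H)\,|\,Y_t=y]-\int_0^t\E\big[\nabla^2V_s(Y_s)\nabla F_s(Y_s)\,|\,Y_t=y\big]\,ds.\]
Hence $L(t)\leq C\sqrt{N/t}+2\beta\int_0^tL(s)\,ds$. The finite number $M=\sup_{t\leq\tau}\sqrt t\,L(t)$ therefore satisfies
\[M\leq C\sqrt N+4\beta\tau M=C\sqrt N+M/2,\]
and $M\leq2C\sqrt N$.
\end{proof}

\subsection{Gaussian tails at all scales}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Use \eqref{eq:mart} with $t=\tau$. By Proposition~\ref{prop:lip}, the quadratic variation of the stochastic integral is at most
\[\frac1n\int_0^\tau L(s)^2\,ds\leq C\Big(1+\log_+\frac1{\beta\varepsilon^2}\Big).\]
The remaining term $F_\tau(H+B_\tau)$ is an $L(\tau)$-Lipschitz function of each of the independent matrices $H$ and $B_\tau$. By (C2) and Gaussian concentration, it is sub-Gaussian with variance parameter $L(\tau)^2(\alpha^{-1}+\tau)/n\leq C\kappa$. Conditioning on $Y_\tau$, we obtain for all real $s$
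\begin{equation}\label{eq:laplace}
\log\E\,e^{s(F(H)-\E F(H))}\leq Cs^2\Big(\kappa+\log_+\frac1{\beta\varepsilon^2}\Big).
\end{equation}

Now choose $\varepsilon=u/(2N\Lambda)$ and $\phi$ supported in $[E,E+\varepsilon]$. Then $\Nc_E\leq F(H)$, while $\E F(H)\leq\E\Nc_E+N\Lambda\varepsilon=\E\Nc_E+u/2$. Thus
\[\P\big(\Nc_E-\E\Nc_E\geq u\big)\leq\P\big(F(H)-\E F(H)\geq u/2\big).\]
Since $\log_+(1/(\beta\varepsilon^2))\leq C+2\log(N/u)$, the bound on the upper tail follows from \eqref{eq:laplace}. The lower tail is treated in the same way with $\phi$ supported in $[E-\varepsilon,E]$. Integrating \eqref{eq:main} against $2u\,du$ over $u\geq1$ gives the variance bound.
\end{proof}

The function $\E\Nc_E$ increases by $1$ between two consecutive $\gamma_j$. A union bound therefore gives, for all $u\geq1$,
\begin{equation}\label{eq:kolm}
\P\Big(d_K(L_N,\mu_N)>\frac{u+1}N\Big)\leq2N\exp\Big(-\frac{c\,u^2}{\kappa+\log N}\Big).
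\end{equation}

\section{Eigenvalues in the bulk of the spectrum}\label{sec:bulk}

In this section $H\in\mathcal C$, and $N$ is large in terms of $\alpha,\beta,K$. Increasing $\beta$ if necessary, we assume $\tau\leq1$. We write $\eta=\Im z>0$. Recall that the Stieltjes transforms of two probability measures at Kolmogorov distance $\Delta$ differ by at most $\pi\Delta/\eta$. No attempt is made to optimize the exponents.

\subsection{Gaussian matrices with an arbitrary mean}

For a deterministic $a\in\Hc_N$ and $s>0$, set
\[g_a(w)=\langle(a-w)^{-1}\rangle,\qquad\widehat m_{a,s}(z)=\E\langle(a+B_s-z)^{-1}\rangle.\]
Let $m_{a,s}$ be the Stieltjes transform of the free convolution of the spectral measure of $a$ with the semicircle law of variance $s$. It is the unique solution in the upper half-plane of
\begin{equation}\label{eq:sub}
m=g_a(z+sm).
\end{equation}
The next two lemmas are variants of classical arguments, for which we refer to \cite{PS} and \cite{Bi} respectively.

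\begin{lem}\label{lem:gauss}
Let $N^{-0.7}\leq t\leq1$, $0<s\leq t$ and $\eta\geq t^{21/20}$. Then
\[|\widehat m_{a,s}(z)-m_{a,s}(z)|\leq CN^{-1/5}\big(1+\Im m_{a,s}(z)\big).\]
\end{lem}

\begin{proof}
Write $G=(a+B_s-z)^{-1}$, $\widehat m=\E\langle G\rangle$, $w=z+s\widehat m$ and $R=(a-w)^{-1}$. Gaussian integration by parts gives
\[(a-w)\E G=1+s\,\E\big[(\langle G\rangle-\widehat m)G\big]+\mathbf 1_{b=1}\frac sN\,\E G^2.\]
Hence $\widehat m=g_a(w)+e$, where
\[e=s\,\E\big[(\langle G\rangle-\widehat m)\langle RG\rangle\big]+\mathbf 1_{b=1}\frac sN\,\E\langle RG^2\rangle.\]
We have $\|R\|\leq1/(s\Im\widehat m)$ and $\E\langle GG^*\rangle=\Im\widehat m/\eta$. For deterministic $A$, the Gaussian Poincar\'e inequality gives $\Var\langle AG\rangle\leq Cs\|A\|^2\Im\widehat m/(N^2\eta^3)$. It follows that
\[|e|\leq\frac{Cs}{N^2\eta^3}+\frac1{N\eta}.\]
Here $s/\eta\leq N^{0.035}$ and $N\eta\geq N^{0.265}$, so both $|e|$ and $s|e|/\eta$ are at most $CN^{-1/5}$. The number $g_a(w)$ solves \eqref{eq:sub} at the point $z+se$. Therefore $\widehat m=m_{a,s}(z+se)+e$. We conclude with the bound $|m'(z)|\leq\Im m(z)/\Im z$, valid for every Stieltjes transform, and Harnack's inequality.
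\end{proof}

\begin{lem}\label{lem:biane}
Assume that $\Im g_a(w)\leq A$ whenever $\Im w\geq As$. Then $\Im m_{a,s}\leq A$, and $(\Im m_{a,s})^3$ is $96A^2/s$-Lipschitz on the upper half-plane.
\end{lem}

\begin{proof}
Write $m=m_{a,s}(z)$, $w=z+sm$ and $v=\Im w>s\Im m$. If $\Im m>A$, then $v>As$, and \eqref{eq:sub} gives a contradiction. This is the first assertion.

Let $I_p=\langle|a-w|^{-p}\rangle$. Then $|g_a'(w)|\leq I_2=\Im m/v\leq1/s$, and
\[m'=\frac{g_a'(w)}{1-sg_a'(w)},\qquad\Re\big(1-sg_a'(w)\big)=1-sI_2+2sv^2I_4.\]
If $sI_2\leq\frac12$, then $|m'|\leq2/s$. Otherwise, put $r=4As$ and use
\[\frac1{x^2+v^2}\leq\frac1{x^2+r^2}+\frac1{x^2+v^2}\cdot\frac{r^2}{x^2+r^2}\]
at the eigenvalues $x$ of $a-\Re w$. The assumption at the point $\Re w+\ii r$ and the Cauchy--Schwarz inequality give
\[\frac1{2s}\leq I_2\leq\frac Ar+(I_4\,Ar)^{1/2}.\]
Thus $I_4\geq1/(64A^2s^3)$, and $2sv^2I_4\geq(\Im m)^2/(32A^2)$. In both cases $(\Im m)^2|m'|\leq32A^2/s$.
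\end{proof}

\subsection{Approximation by a matrix with a Gaussian component}

In the notation of Section~\ref{sec:noise}, set
\[a_t=\E[H\,|\,Y_t],\qquad H^t=a_t+\widetilde B_t.\]
The two terms of $H^t$ are independent, and the second one is Gaussian.

\begin{prop}\label{prop:compare}
Let $N^{-0.7}\leq t\leq\tau$. With probability at least $1-e^{-N}$,
\begin{equation}\label{eq:couple}
\|H-H^t\|\leq Ct^{3/2}.
\end{equation}
Moreover, with probability at least $1-1/N$, the matrix $a=a_t$ has the following properties.
\begin{enumerate}
\item[(a)] $|m_{a,t}(z)-m_N(z)|\leq Ct^{1/4}$ for all $z$ with $\eta\geq t^{21/20}$.
\item[(b)] For all $s\in[t/2,t]$, $\Im m_{a,s}\leq C$ and $(\Im m_{a,s})^3$ is $C/t$-Lipschitz.
\end{enumerate}
\end{prop}

\begin{proof}
Apply \eqref{eq:mart} to linear functions. By \eqref{eq:tweedie},
\[H-H^t=-\int_0^t(t-r)\,\nabla^2V_{t-r}(Z_r)\,d\widetilde B_r.\]
For a unit vector $v$, the scalar product of the right-hand side with $vv^*$ is a stochastic integral with quadratic variation at most $4\beta^2t^3/n$, by \eqref{eq:hess}. Hence \eqref{eq:couple} follows from \eqref{eq:net}.

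Let $\Delta$ be the Kolmogorov distance between the spectral measure of $H^t$ and $\mu_N$. We combine \eqref{eq:kolm}, \eqref{eq:couple}, Weyl's inequality and the bound $\Lambda$ on the density of $\mu_N$. This gives
\[\Delta\leq C\Big(t^{3/2}+\frac{(\log N)^2}N\Big)\]
outside an event of probability $N^{-2}$. With probability at least $1-1/N$, this event has conditional probability at most $1/N$ given $Y_t$, and then $\E[\Delta\,|\,Y_t]$ obeys a bound of the same form. In that case, for $\eta\geq t^{21/20}$,
\[|\widehat m_{a,t}(z)-m_N(z)|\leq C\big(t^{9/20}+N^{-1/5}\big)\leq Ct^{1/4}.\]
Since $\Im m_N\leq\pi\Lambda$, Lemma~\ref{lem:gauss} shows first that $\Im m_{a,t}$ is bounded in this region, by a constant $A_0$, and then that (a) holds.

To prove (b), associate with $w$ in the upper half-plane the point $z=w-tg_a(w)$. If $\Im z\geq t$, then $g_a(w)=m_{a,t}(z)$ by \eqref{eq:sub}, so $\Im g_a(w)\leq A_0$. In particular, $\Im z=t$ forces $\Im w\leq(1+A_0)t$. As $w$ moves up a vertical line, $\Im z$ is continuous and tends to infinity. Hence $\Im z>t$, and $\Im g_a(w)\leq A_0$, whenever $\Im w>(1+A_0)t$. Lemma~\ref{lem:biane} thus applies with $A=2A_0+3$.
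\end{proof}

\subsection{Regularity of the density and local statistics}

\begin{proof}[Proof of Theorem~\ref{thm:univ}\,(i)]
Let $N^{-0.7}\leq t\leq\tau$ and $y=t^{21/20}$. Choose a matrix $a$ with properties (a) and (b). On a disc of radius $y$ centered at height $2y$, the oscillation of $\Im m_N$ is at most
\[Ct^{1/4}+C(y/t)^{1/3}\leq Cy^{1/63}.\]
Since $\Im m_N$ is harmonic, $|m_N'|\leq Cy^{-62/63}$ at the center of the disc. For $\eta\geq2\tau^{21/20}$ we simply use $|m_N'(z)|\leq\pi\Lambda/\eta$. Thus $|m_N'(z)|\leq C\eta^{-62/63}$ for all $\eta\geq N^{-0.73}$. Integrating along vertical and horizontal segments, and using $|m_N|\leq1$ at height $1$, we get
\begin{equation}\label{eq:holder}
|m_N(z)|\leq C,\qquad|m_N(z)-m_N(z')|\leq C|z-z'|^{1/63}\qquad(\Im z,\Im z'\geq N^{-0.73}).
\end{equation}
This contains the claim for large $N$. For bounded $N$ it is trivial.
\end{proof}

For part (ii) we use the following result, which holds in both symmetry classes.

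\begin{thm}[Landon, Sosoe and Yau {\cite[Theorem 2.2]{LSY}}]\label{thm:lsy}
Fix $\sigma,c_1,C_1>0$. Let $\eta_*\geq N^{-1+\sigma}$, $\ell\leq N^{-\sigma}$ and $N^\sigma\eta_*\leq s\leq N^{-\sigma}\ell^2$. Let $a\in\Hc_N$ be deterministic, with $\|a-E\|\leq N^{C_1}$ and
\[c_1\leq\Im g_a(x+\ii\eta)\leq C_1\qquad\text{for }|x-E|\leq\ell,\quad\eta_*\leq\eta\leq10.\]
Set $\rho=\frac1\pi\Im m_{a,s}(E+\ii0)$. Then the correlation functions of the points $N\rho\,(\lambda_j(a+B_s)-E)$, integrated against smooth compactly supported test functions, converge to those of the sine process, uniformly in $a$.
\end{thm}

The sine process is determined by its correlation functions, so the points also converge in distribution.

\begin{proof}[Proof of Theorem~\ref{thm:univ}\,(ii)]
Write $E=E_N$. This sequence is bounded, by \eqref{eq:net} and the lower bound on $\varrho_N(E)$. Take
\[t=N^{-0.7},\qquad s=N^{-0.71},\qquad\eta_*=N^{-0.72},\qquad\ell=N^{-0.1}.\]
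By \eqref{eq:couple}, corresponding eigenvalues of $H$ and $H^t$ differ by $O(N^{-1.05})$ with high probability. It is thus enough to consider $H^t$. Split its Gaussian part as
\[H^t=X+(\widetilde B_t-\widetilde B_{t-s}),\qquad X=a_t+\widetilde B_{t-s}.\]
We check that $X$ satisfies the assumptions of Theorem~\ref{thm:lsy} with probability tending to $1$. The norm condition is clear from $\E\|a_t\|\leq\E\|H\|\leq C$.

Condition on $a=a_t$ and assume (a) and (b). Then $X$ is Gaussian and satisfies (C1) and (C2) with $\kappa=1$. By \eqref{eq:kolm} and Lemma~\ref{lem:gauss}, with high probability,
\[g_X(z)=m_{a,t-s}(z)+o(1)\qquad\text{uniformly for }\eta\geq\eta_*.\]
The semigroup property of free convolution reads
\[m_{a,t}(z)=m_{a,t-s}\big(z+s\,m_{a,t}(z)\big),\]
and $m_{a,t}$ is bounded for $\eta\geq\eta_*$ by (a) and \eqref{eq:holder}. Property (b) then gives $\Im m_{a,t-s}(z)=\Im m_{a,t}(z)+O((s/t)^{1/3})$. Using (a) once more,
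\begin{equation}\label{eq:reg}
\Im g_X(z)=\Im m_N(z)+o(1)\qquad\text{uniformly for }\eta\geq\eta_*.
\end{equation}
By \eqref{eq:holder}, $\Im m_N$ is bounded below at the points of height at least $\eta_*$ in a fixed neighborhood of $E$. Harnack's inequality extends this lower bound up to height $10$. Theorem~\ref{thm:lsy} therefore applies conditionally on $X$.

It remains to identify the density $\rho$. Let $z=E+\ii\eta$ with $\eta\leq\eta_*$, and set $m=m_{X,s}(z)$ and $w=z+sm$. From \eqref{eq:sub},
\[|m|^2\leq\frac{\Im g_X(w)}{\Im w}\leq\frac1s.\]
In particular $|w-E|\leq\ell$. The function $y\mapsto\Im g_X(\Re w+\ii y)/y$ is decreasing, and its value at $\eta_*$ is at least $c/\eta_*>1/s$. Hence $\Im w\geq\eta_*$. By \eqref{eq:reg} and \eqref{eq:holder},
\[\Im m=\Im g_X(w)=\pi\varrho_N(E)+o(1).\]
Letting $\eta\to0$ gives $\rho=\varrho_N(E)+o(1)$, which completes the proof.
\end{proof}

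\subsection{Variance of individual eigenvalues}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
Constants may now depend on $\rho_0$. By \eqref{eq:net}, $\E\|H\|^4\leq C$ and $|\gamma_j|\leq C$. We may therefore assume that $N$ is large.

By Theorem~\ref{thm:univ}\,(i), there is $\delta>0$ such that $\varrho_N\geq\rho_0/2$ on $[\gamma_j-\delta,\gamma_j+\delta]$. For large $N$ and every $x$ in this interval,
\[N\mu_N\big((x,x+1/N)\big)\geq\rho_0/4.\]
Indeed, along a sequence of counterexamples, Theorem~\ref{thm:univ}\,(ii) and Fatou's lemma would make the lower limit of the left-hand side at least $\rho_0/2$.

Summing over adjacent intervals, we get $\E\Nc_{\gamma_j+r/N}\geq j+cr$ and $\E\Nc_{\gamma_j-r/N}\leq j-cr$ for $C\leq r\leq\delta N$. Now $\lambda_j>x$ means $\Nc_x<j$, and $\lambda_j<x$ implies $\Nc_x\geq j$. Theorem~\ref{thm:count} thus gives
\[\P\Big(|\lambda_j-\gamma_j|>\frac rN\Big)\leq4\exp\Big(-\frac{c\,r^2}{\log N}\Big),\qquad C\leq r\leq\delta N.\]
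Integrating in $r$, the event $\{|\lambda_j-\gamma_j|\leq\delta\}$ contributes at most $C\log N/N^2$ to $\E[(\lambda_j-\gamma_j)^2]$. Its complement has probability at most $4e^{-cN^2/\log N}$, and its contribution is negligible by the Cauchy--Schwarz inequality.
\end{proof}

We finally count the indices left out by the theorem. Let $\rho_0<1$ and $y=\rho_0^{63}$. If $\varrho_N(x)<\rho_0$ and $N$ is large, \eqref{eq:holder} gives
\[\mu_N([x-y,x+y])\leq2y\Im m_N(x+\ii y)\leq Cy\rho_0,\]
with $C$ independent of $\rho_0$. The $\gamma_j$ with $\varrho_N(\gamma_j)<\rho_0$ are covered by $C/y$ such intervals. There are thus at most $C\rho_0N+C/y$ of them.

\section{A corollary on rates of convergence}\label{sec:rate}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
The bound on the Kolmogorov distance is obtained by integrating \eqref{eq:kolm}. For the Wasserstein distance, we use the formula
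\[W_1(L_N,\mu_N)=\frac1N\int_\R|\Nc_E-\E\Nc_E|\,dE.\]
Let $R=K+13/\sqrt\alpha$. By Theorem~\ref{thm:count}, the range $|E|\leq R$ contributes at most $C\sqrt{\log N}/N$ in expectation. For $|E|>R$, we have $\E|\Nc_E-\E\Nc_E|\leq2N\,\P(\|H\|\geq|E|)$. By \eqref{eq:net}, this range contributes at most $Ce^{-N}$.
\end{proof}

\section{Variance bounds and universality for multi-matrix models}\label{sec:multi}

Let $P$ be a self-adjoint polynomial in $d$ non-commuting variables, with real coefficients if $b=1$. For $x=(x_1,\dots,x_d)\in\Hc_N^d$, set $V(x)=\Tr P(x)$. Assume that, for some $\alpha>0$ and all $N$, the function
\[V_0(x)=V(x)-\frac\alpha2\|x\|_2^2\]
is convex. Since $\Tr A^4$ is a convex function of $A$, an example is $P=\sum_ix_i^2+\sum_kg_k\,l_k(x)^4$, with arbitrary real linear forms $l_k$ and arbitrary couplings $g_k\geq0$. Let $(H_1,\dots,H_d)$ have density proportional to $e^{-nV}$.

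\begin{thm}\label{thm:multi}
Let $H$ be one of the $H_i$, or a fixed non-zero real linear combination of them. Then $\Var(\Nc_E)\leq C\log N$ for all $E\in\R$ and $N\geq2$. Moreover, Theorems~\ref{thm:univ} and~\ref{thm:bulk} and Corollary~\ref{cor:rate} hold for $H$. The constants depend on $P$ and on the linear combination.
\end{thm}

The Hessian of $V$ is unbounded in general, so we modify $V$ outside a set of very high probability. The construction is a standard one in smooth convex interpolation (see \cite{THG}).

\begin{proof}
After a linear change of variables, we may assume that $H=H_1$. The function $V$ is strictly convex and invariant under simultaneous conjugation. Its minimizer $x^*$ therefore consists of multiples of the identity, with coefficients independent of $N$. For $R>0$, let $\mathcal K_R=\{x:\max_i\|x_i\|\leq R\}$.

\smallskip\noindent\emph{Step 1: a norm bound.}
Let $\widetilde V$ be any $C^1$ conjugation invariant potential, minimized at $x^*$, such that $\widetilde V-\frac\alpha2\|\cdot\|_2^2$ is convex. Let $X$ have density proportional to $e^{-n\widetilde V}$. Integration by parts gives
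\[n\alpha\,\E\|X-x^*\|_2^2\leq n\,\E\big[\nabla\widetilde V(X)\cdot(X-x^*)\big]\leq dN^2.\]
Each $\E X_i$ is a multiple of the identity, so $\|\E X_i-x_i^*\|^2\leq2d/\alpha$. By \eqref{eq:net}, there is $R$, depending only on $P$ and $\alpha$, such that $\P(X\notin\mathcal K_R)\leq de^{-N}$ and $x^*$ is interior to $\mathcal K_R$.

\smallskip\noindent\emph{Step 2: modification of the potential.}
Since $P$ is a polynomial, there is $M$ independent of $N$ such that $\nabla^2V_0\leq M$ on $\mathcal K_{R+1}$, and each component of $\nabla V_0$ has operator norm at most $M/2$ on $\mathcal K_R$. For $y\in\mathcal K_R$, let $g_y=\nabla V_0(y)$ and let $T_y$ be the affine function tangent to $V_0$ at $y$.

If $y,y'\in\mathcal K_R$, the point $x=y-(g_y-g_{y'})/M$ lies in $\mathcal K_{R+1}$. Hence
\[T_{y'}(x)\leq V_0(x)\leq T_y(x)+\frac M2\|x-y\|_2^2,\]
which rearranges to
\begin{equation}\label{eq:interp}
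T_{y'}(y)+\frac1{2M}\|g_y-g_{y'}\|_2^2\leq V_0(y).
\end{equation}
Define
\[\Phi(w)=\sup_{y'\in\mathcal K_R}\Big(T_{y'}(w)+\frac{\|g_{y'}\|_2^2}{2M}\Big),\qquad\widetilde V_0(x)=\inf_w\Big(\Phi(w)+\frac M2\|x-w\|_2^2\Big).\]
As the Moreau envelope of a convex function, $\widetilde V_0$ is convex with an $M$-Lipschitz gradient. It is conjugation invariant, and $\widetilde V_0\geq T_y$ for every $y\in\mathcal K_R$. Choosing $w=y-g_y/M$ and using \eqref{eq:interp}, we also get $\widetilde V_0(y)\leq V_0(y)$. Thus $\widetilde V=\widetilde V_0+\frac\alpha2\|\cdot\|_2^2$ coincides with $V$ on $\mathcal K_R$, and $\alpha\leq\nabla^2\widetilde V\leq\beta$ with $\beta=\alpha+M$.

\smallskip\noindent\emph{Step 3: conclusion.}
Step 1 applies to both $V$ and $\widetilde V$. The two laws have proportional densities on $\mathcal K_R$, so their total variation distance is at most $Ce^{-N}$.

The bounds $\alpha\leq\nabla^2\widetilde V\leq\beta$ pass to the potential of the first marginal. The lower bound does so by the Pr\'ekopa--Leindler inequality (see \cite{BL}), and the upper bound because an integral of log-convex functions is log-convex. This marginal therefore belongs to $\mathcal C$, for parameters independent of $N$.

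It follows that $H$ satisfies Theorem~\ref{thm:univ}, and that it satisfies \eqref{eq:main} up to an additive error $Ce^{-N}$ and a change of constants. It also satisfies (C2) and $\|\E H\|\leq C$, hence the norm bound \eqref{eq:net}. The variance bound for $\Nc_E$ follows. The proofs of Theorem~\ref{thm:bulk} and Corollary~\ref{cor:rate} use nothing else, and they are not affected by the exponentially small error.
\end{proof}

\end{document}
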